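\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\lm}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}

\title[Triple products below the Weyl bound]{Triple products of Maass forms below the Weyl bound and Hecke operators}
\author{Claude}
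\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix two Maass forms with different eigenvalues on a congruence arithmetic surface. We prove that their normalized triple products with a third form of spectral parameter about $T$ have bounded mean square on intervals of length $T^{1/3}(\log T)^{-1/6}$. The resulting bound $T^{4/3}(\log T)^{-1/6}$ improves the bound $T^{5/3}$ of Bernstein and Reznikov and lies below the Weyl bound. The proof expands an invariant quadrilinear functional in two ways and estimates one of the expansions with a mollifier made of Hecke operators.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maass forms}
Let $\Gamma$ be a lattice in the isometry group $G=PGL_2(\R)$ of the hyperbolic plane $\uH$, and let $Y=\Gamma\backslash\uH$. By a \emph{Maass form} we mean an $L^2$-normalized eigenfunction of the Laplacian on $Y$ with non-zero eigenvalue, which is cuspidal if $Y$ has cusps. Choose an orthonormal basis $\{\phi_i\}$ of Maass forms and write the eigenvalues as $(1-\lm_i^2)/4$.

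We consider \emph{congruence} lattices, whose definition is recalled in Section~\ref{s:space}. They include $SL_2(\Z)$, its congruence subgroups, and the co-compact groups which uniformize Shimura curves over totally real fields.

\subsection{Triple products}
Given two Maass forms $\phi$ and $\phi'$, put
\begin{equation}\label{e:di}
c_i=\int_Y\phi\,\phi'\phi_i\,dv,\qquad d_i=(1+|\lm_i|)^2e^{\frac\pi2|\lm_i|}\,|c_i|^2 .
\end{equation}
Up to bounded factors this is the normalization of J.~Bernstein and A.~Reznikov, who conjectured that $d_i\ll|\lm_i|^\eps$. For every co-compact lattice they proved the mean-value bound $\sum_{|\lm_i|\le T}d_i\ll T^2$ in \cite{BR1}. The main theorem of \cite{BR2} is the bound
\begin{equation}\label{e:BR}
\sum_{||\lm_i|-T|\le T^{1/3}}d_i\ll T^{5/3}.
\end{equation}

The sum \eqref{e:BR} has about $T^{4/3}$ terms, and the estimate $T^{4/3+\eps}$ for it is called the \emph{Weyl bound}. V.~Blomer, S.~Jana and P.~Nelson \cite{BJN} proved it for $\Gamma=SL_2(\Z)$. Its analog for holomorphic $\phi$, $\phi'$ is due to E.~Suvitie \cite{Su} for $SL_2(\Z)$, and to A.~Adve et al.\ \cite{A} for all lattices. As explained in \cite[\S1.2]{BJN}, the exponent $4/3$ is the natural limit of spectral methods. A sum over an interval of length $H$ is dual to a sum over an interval of length $T/H$, and for $H=T^{1/3}$ both have $T^{4/3}$ terms.

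\subsection{Results}\label{s:results}
We show that one can pass this limit. Implied constants may depend on $Y$, $\phi$ and $\phi'$ throughout.

\begin{thmA}
Let $\Gamma$ be a congruence lattice, and let $\phi$, $\phi'$ be Maass forms with different eigenvalues. Then for $T\ge2$
\[
\sum_{|\lm_i|\in I_T}d_i\ll \frac{T^{4/3}}{(\log T)^{1/6}},
\]
where $I_T$ is the interval of length $T^{1/3}(\log T)^{-1/6}$ with center $T$.
\end{thmA}

By Weyl's law the right side is the order of magnitude of the number of terms. We deduce Theorem~A from a more precise statement about Hecke eigenforms.

Let $\phi$, $\phi'$ be Hecke--Maass forms (see Section~\ref{s:space}) and $\pi$, $\pi'$ the associated unitary cuspidal representations of $GL_2$. By \cite{GJ} their adjoint lifts are isobaric sums $\Ad\pi=\boxplus\, n_\Pi\Pi$ and $\Ad\pi'=\boxplus\, n'_\Pi\Pi$ of unitary cuspidal representations $\Pi$. Set
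\begin{equation}\label{e:m}
m=\sum_\Pi(n_\Pi-n'_\Pi)^2 .
\end{equation}
If $\pi'$ is not a twist of $\pi$ by a character, the two lifts differ by \cite[Theorem 4.1.2]{Ra}. Both have degree $3$, so in this case $m\ge2$.

\begin{thmB}
Let $\phi$, $\phi'$ be Hecke--Maass forms. For $T\ge2$ and $T^{1/3}(\log T)^{-m/12}\le H\le T/2$,
\[
\sum_{||\lm_i|-T|\le H}d_i\ll TH .
\]
\end{thmB}

Suppose that $\Gamma=SL_2(\Z)$, that all three forms are Hecke eigenforms, and that $\phi\phi'\phi_i$ is even under $z\mapsto-\bar z$. Then Watson's formula \cite{Wa} and Stirling's formula give $d_i\asymp L(\frac12,\phi\otimes\phi'\otimes\phi_i)/L(1,\Ad\phi_i)$. Orthogonal eigenforms of level one are not twists of each other. Hence we obtain

\begin{cor}
Let $\phi$, $\phi'$ be orthogonal Hecke--Maass cusp forms for $SL_2(\Z)$. Then
\[
\sum_{|\lm_i|\in I_T}\frac{L(\frac12,\phi\otimes\phi'\otimes\phi_i)}{L(1,\Ad\phi_i)}\ll\frac{T^{4/3}}{(\log T)^{1/6}},
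\]
where $\phi_i$ runs over the Hecke--Maass cusp forms for which $\phi\phi'\phi_i$ is even. The terms are non-negative, so each of them satisfies the same bound.
\end{cor}

\subsubsection{Remarks}
1. The results are unconditional. In particular, $\phi$ and $\phi'$ may have exceptional eigenvalues.

2. The natural goal is a bound $T^{4/3-\delta}$ for all lattices and all pairs of forms, and we do not reach it. Our saving is logarithmic and needs Hecke operators. For $\phi=\phi'$ we have $m=0$, and Theorem~B gives only $T^{4/3}$. We estimate the dual sum by absolute values, and going further seems to require cancellation in that sum.

3. The closest earlier argument is that of D.~Chatzakos, G.~Cherubini, S.~Lester and M.~Risager \cite{CCLR}. They gain the same factor $(\log X)^{-1/6}$ in the hyperbolic circle problem at two Heegner points of different discriminants, by bounding a fractional moment with the mollifiers of M.~Radziwi\l\l\ and K.~Soundararajan \cite{RS}. Such mollifiers are applied to toric periods in \cite{BBR}. Moments of the type that we need were bounded in \cite{HHL}, for varying $\phi$ and $\phi'$, under the Riemann and Ramanujan hypotheses.

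\medskip
In Section~2 we reduce the theorems to two propositions. Sections 3 and 4 are preparatory. Section~5 contains the arithmetic part of the proof and Sections 6--7 the analytic part. Two computations are left to the appendices. A lemma or proposition is cited by the number of its subsection.

\section{Outline of the proof}

\subsection{The diagonal form}
The forms $\phi$, $\phi'$ generate irreducible representations $V$, $V'$ of $G$, with realizations $\nu$, $\nu'$ in functions on the automorphic space $X$. As in \cite{BR2}, the $d_i$ are coefficients in the spectral decomposition of the Hermitian form $H_\Delta$ on $V\otimes V'$ given by $H_\Delta(v\otimes v')=\|\nu(v)\nu'(v')\|^2$.

This form comes from the invariant functional on $V\otimes V'\otimes\bar V\otimes\bar V'$ which integrates a product of four functions. We may also decompose that functional by multiplying $V$ with $\bar V$ and $V'$ with $\bar V'$. This device goes back to \cite{Re}, \cite{Ve} and \cite{MV}; it is the crossing equation of \cite{A}. The second decomposition runs over the irreducible constituents $\s$ of $L^2(X)$. To a constituent of the principal series, with parameter $\lm=2it_\s$, we attach numbers $D_\s,D'_\s\ge0$ in Section~\ref{s:coeff}. They are the analogs of $d_i$ for the pairs $(\phi,\bar\phi)$ and $(\phi',\bar\phi')$. We also write $t_i=|\lm_i|/2$.

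\subsection{Sums over short intervals}\label{s:short}
Comparison of the two decompositions gives the following bound, which does not use Hecke operators.

\begin{prop}
There is a constant $C$ such that for large $T$ and $T^{1/4}\le H\le T^{1/2}$,
\[
\sum_{|t_i-T|\le H}d_i\ll TH+H\sum_{1\le t_\s\le CT/H}t_\s^{-1/2}\,(D_\s D'_\s)^{1/2}.
\]
\end{prop}

It is essential that no power of $\log T$ is lost here.

\subsection{The mixed mean-value estimate}\label{s:mixed}
Each of the sequences $D_\s$, $D'_\s$ is bounded on average. However, they are concentrated on different parts of the spectrum. When $\s$ is weighted by $D_\s$, its Hecke eigenvalue at $\fp$ has mean close to $b_\fp/\sqrt{N\fp}$, where $b_\fp$ is the squared absolute value of the Hecke eigenvalue of $\phi$. The weight $D'_\s$ gives another mean, and the differences accumulate over the primes.

\begin{prop}
For Hecke--Maass forms $\phi$, $\phi'$ and $M\ge2$,
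\[
\sum_{1\le t_\s\le M}(D_\s D'_\s)^{1/2}\ll M^2(\log M)^{-m/8}.
\]
\end{prop}

\subsection{Proof of Theorems A and B}
The two propositions and dyadic summation give
\[
\sum_{|t_i-T|\le H}d_i\ll TH+T^{3/2}H^{-1/2}(\log T)^{-m/8}.
\]
The two terms are equal for $H=T^{1/3}(\log T)^{-m/12}$. A longer interval can be cut into pieces of about this length, and bounded $T$ is trivial. This proves Theorem~B.

The sum of $|c_i|^2$ over an eigenspace is the squared norm of the projection of $\phi\phi'$ to it. In Theorem~A we may therefore pass to a finite cover, extend by zero, and work on one of the surfaces $Y_U$ of Section~\ref{s:space}. There $\phi$ and $\phi'$ are finite linear combinations of Hecke--Maass forms with the same Laplace eigenvalues as $\phi$ and $\phi'$ respectively. A twist does not change the Laplace eigenvalue, so $m\ge2$ for each of the resulting pairs. Since $(\sum_{|\lm_i|\in I_T}d_i)^{1/2}$ is a seminorm in the function $\phi\phi'$, Theorem~A follows from Theorem~B. \qed

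\section{Representation-theoretic setting}

\subsection{Automorphic space}\label{s:space}
Let $F$ be a totally real number field and $B$ a quaternion algebra over $F$ which is split at exactly one real place. Let $B^+$ be the group of elements with totally positive reduced norm, and $\hat B^\times$ the group of finite ideles of $B$. For a compact open subgroup $U\subset\hat B^\times$ put
\[
X_U=B^+\backslash(G\times\hat B^\times/U),\qquad Y_U=X_U/K,\qquad K=PO(2).
\]
The surface $Y_U$ is a finite disjoint union of quotients of $\uH$ by lattices. A \emph{congruence lattice} is a lattice which contains one of these, for some $F$, $B$ and $U$. We give $X_U$ its natural invariant probability measure and denote right translation by $R$.

Fix $U$, and write $X=X_U$, $Y=Y_U$. Choose a finite set $S$ of primes such that $B$ is split at the primes outside $S$ and $U=U_S\times U^S$ with $U^S=\prod_{\fp\notin S}GL_2(\mathcal O_\fp)$. All primes below lie outside $S$, and $q=N\fp$. For $\fn=\prod\fp^{n_\fp}$ let $\gamma_\fn\in\hat B^\times$ have components $\mathrm{diag}(\varpi_\fp^{n_\fp},1)$, where $\varpi_\fp$ is a uniformizer. The Hecke operator $\cH_\fn$ is the \emph{average} of $R$ over $U^S\gamma_\fn U^S$. We put $\cT_\fp=(q^{1/2}+q^{-1/2})\cH_\fp$.

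A \emph{Hecke--Maass form} is a Maass form on $Y$ which is an eigenfunction of all $\cH_\fn$ and of the central subgroups $F_\fp^\times$. Such forms span each eigenspace of Maass forms. From now on $\phi$ and $\phi'$ are Hecke--Maass forms. We write $\cH_\fn\phi=\omega(\fn)\phi$, and denote by $b_\fp$, $b'_\fp$ the squared absolute values of the eigenvalues of $\cT_\fp$ on $\phi$, $\phi'$.

The Jacquet--Langlands correspondence attaches to $\phi$, $\phi'$ the representations $\pi$, $\pi'$ of Section~\ref{s:results}. By \cite{KS} their Satake parameters at $\fp$ have absolute values between $q^{-1/9}$ and $q^{1/9}$. In particular $b_\fp,b'_\fp\le4q^{2/9}$.

\subsection{Models}\label{s:models}
Let $V_\lm$ be the space of smooth even functions on $\R^2\setminus0$, homogeneous of degree $\lm-1$, with the action $(gv)(\cdot)=|\det g|^{(\lm-1)/2}v(g^{-1}\cdot)$. Let $e_\lm$ be the vector equal to $1$ on the unit circle. We use the charts $x\mapsto(x,1)$ and $y\mapsto(1,y)$ on the projective line. In these charts $g_c=\mathrm{diag}(c,1)$, $c>0$, acts by
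\begin{equation}\label{e:dil}
(g_cv)(x)=c^{(\lm-1)/2}v(x/c),\qquad (g_cv)(y)=c^{(1-\lm)/2}v(cy).
\end{equation}

We have $\phi=\nu(e_\tau)$ and $\phi'=\nu'(e_{\tau'})$, where $\nu$, $\nu'$ are continuous $G$-maps from $V_\tau$, $V_{\tau'}$ to the space of smooth functions on $X$ with bounded derivatives of all orders $\ge0$. As $V_\tau\simeq V_{-\tau}$, we may take $\tau,\tau'\in i\R\cup(-1,0)$. Write
\[
\tau=-\kappa+\alpha,\qquad\tau'=-\kappa'+\beta,\qquad \kappa,\kappa'\in[0,1),\quad\alpha,\beta\in i\R .
\]
Complex conjugation identifies $\bar V_\tau$ with $V_{\bar\tau}$, and we set $\bar\nu(v)=\overline{\nu(\bar v)}$. For $v\in V_\tau$ with compact support in one of the charts, the invariant Hermitian form is a constant multiple of $\int|\hat v(s)|^2|s|^{-\kappa}ds$. Tensor products are always completed, so their elements are smooth functions of several variables.

\subsection{Decomposition of $L^2(X)$}
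Let $L_0$ be the space of locally constant functions on $X$, and $\pr_0$ the orthogonal projection to it. Decompose $L_0^\perp$ into irreducible representations $\s$ of $G$ on which the Hecke operators and the groups $F_\fp^\times$ act by scalars. We denote the projections by $\pr_\s$. If $X$ is not compact, every sum over $\s$ includes the integral over the continuous spectrum.

We normalize the Casimir operator to act on $V_{2it}$ by $-\frac14-t^2$, and write its eigenvalue on $\s$ as $-\frac14-t_\s^2$. Thus $t_\s^2$ is real. If $t_\s^2>0$ we take $t_\s>0$. In this case $\s$ is isomorphic to $V_{-2it_\s}$ or to its twist by $\mathrm{sgn}\det$, with the squared norm $\int_\R|v(z,1)|^2dz$, and we fix an isometric isomorphism.

\subsection{Spectral gap}
We need the uniform decay of matrix coefficients on congruence quotients. It follows from the Jacquet--Langlands correspondence and the bound of \cite{GJ} towards Selberg's conjecture (see \cite[\S2.5]{MV} and \cite[\S9]{Ve}). There are $\theta>0$ and $C$ such that for \emph{every} compact open $U'$, all $c\ge1$ and all smooth $\Phi_1,\Phi_2$ on $X_{U'}$,
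\begin{equation}\label{e:mix}
\big|\langle R(g_c^{\pm1})\Phi_1,\Phi_2\rangle-\langle\pr_0\Phi_1,\pr_0\Phi_2\rangle\big|\le Cc^{-\theta}\|\Phi_1\|_*\|\Phi_2\|_* .
\end{equation}
Here $\|\Phi\|_*$ is the sum of the $L^2$-norms of $\Phi$ and of its derivative along $K$.

\section{Triple products and test vectors}

\subsection{Model trilinear functionals}
For $v_1,v_2\in\R^2$ write $[v_1,v_2]=\det(v_1,v_2)$. Let $\tau_1,\tau_2\in i\R\cup(-1,0)$ and $\lm\in i\R$. The kernel
\begin{equation}\label{e:kernel}
K_{\tau_1,\tau_2,\lm}=|[v_1,v_2]|^{\frac{-1-\tau_1-\tau_2+\lm}2}\,|[v_1,v_3]|^{\frac{-1-\tau_1+\tau_2-\lm}2}\,|[v_2,v_3]|^{\frac{-1+\tau_1-\tau_2-\lm}2}
\end{equation}
is integrable on $(S^1)^3$ and defines an invariant functional $l^{mod}$ on $V_{\tau_1}\otimes V_{\tau_2}\otimes V_\lm$. If $V_\lm$ is twisted by $\mathrm{sgn}\det$, we multiply the kernel by $\mathrm{sgn}([v_1,v_2][v_2,v_3][v_3,v_1])$. An invariant functional on a product of three irreducible representations of $G$ is unique up to a scalar (see \cite{Lo} and \cite[\S4.2]{BR2}). Hence, for $t_\s>0$, every continuous $G$-map $V_{\tau_1}\otimes V_{\tau_2}\to\s$ is a multiple of the integral operator $T_\s$ with this kernel, taken at $\lm=2it_\s$.

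The value on the $K$-fixed vectors is computed in \cite[Appendix A]{BR1}. Up to a non-zero factor independent of $\lm$, it is
\[
\Gamma\big(\tfrac{1+\tau_1-\tau_2-\lm}4\big)\Gamma\big(\tfrac{1-\tau_1+\tau_2-\lm}4\big)\Gamma\big(\tfrac{1-\tau_1-\tau_2+\lm}4\big)\Gamma\big(\tfrac{1-\tau_1-\tau_2-\lm}4\big)\Big/\Gamma\big(\tfrac{1-\lm}2\big).
\]
By Stirling's formula, for $|\lm|\ge1$,
\begin{equation}\label{e:stirling}
|l^{mod}(e_{\tau_1}\otimes e_{\tau_2}\otimes e_\lm)|^2\asymp|\lm|^{-2-\mathrm{Re}(\tau_1+\tau_2)}e^{-\frac\pi2|\lm|}.
\end{equation}

\subsection{The coefficients}\label{s:coeff}
Multiplication of functions gives a map $V_\tau\otimes V_{\tau'}\to L^2(X)$, and $H_\Delta(w)$ is the squared norm of the image of $w$. For $t_i\ge1$ let $\s_i\subset L^2(X)$ be generated by $\bar\phi_i$. The projection of our map to $\s_i$ equals $a_iT_{\s_i}$ for some scalar $a_i$. From \eqref{e:di}, \eqref{e:stirling} and Bessel's inequality we get
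\begin{equation}\label{e:bessel}
d_i\asymp t_i^{\kappa+\kappa'}|a_i|^2,\qquad\sum_i|a_i|^2\,\|T_{\s_i}w\|^2\le H_\Delta(w).
\end{equation}

We also have the multiplication maps
\[
\mu:V_\tau\otimes V_{\bar\tau}\to L^2(X),\qquad\mu':V_{\tau'}\otimes V_{\bar\tau'}\to L^2(X),
\]
where $\mu(v_1\otimes v_2)=\nu(v_1)\bar\nu(v_2)$ and $\mu'$ is defined in the same way. They are continuous, and hence Hilbert--Schmidt for a Sobolev norm of sufficiently high order. It follows that $\pr_\s\mu$ and $\pr_\s\mu'$ are continuous $G$-maps for (almost) all $\s$, and
\begin{equation}\label{e:HS}
\sum_\s\|\pr_\s\mu\|_{HS}\,\|\pr_\s\mu'\|_{HS}<\infty .
\end{equation}
For $t_\s\ge1$ we write $\pr_\s\mu=a_\s T_\s$ and $\pr_\s\mu'=a'_\s T_\s$, and define
\[
D_\s=t_\s^{2\kappa}|a_\s|^2,\qquad D'_\s=t_\s^{2\kappa'}|a'_\s|^2 .
\]

\subsection{Test vectors}\label{s:test}
Fix a non-zero function $\chi\ge0$ in $C_c^\infty(-\eps,\eps)$, where $\eps$ is sufficiently small in terms of $\tau$ and $\tau'$. In a tensor product we use the chart $x$ for the first factor and the chart $y$ for the second. Put
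\[
u(x,y)=\log\frac{1-xy}{(1-x)(1-y)} .
\]
For $t\in\R$ and $M\ge2$ define
\begin{align*}
w_t&=\chi(x)\chi(y)e^{-itu(x,y)}\in V_\tau\otimes V_{\tau'},\\
w^M&=M^{1+\kappa}\chi(Mx)\chi(My)\in V_\tau\otimes V_{\bar\tau}.
\end{align*}
Let $\Phi_M=\mu(w^M)$, and let $\Phi'_M$ be the function constructed in the same way from $\phi'$.

\begin{lem}
\emph{(1)} For large $t$ we have $\sum_{|t_i-t|\le1}d_i\ll t^{1+\kappa+\kappa'}H_\Delta(w_t)$.

\emph{(2)} For $1\le t_\s\le M$ we have $D_\s\ll M^2\|\pr_\s\Phi_M\|^2$ and $D'_\s\ll M^2\|\pr_\s\Phi'_M\|^2$.
\end{lem}

\begin{proof}
At the points $(x,1)$, $(1,y)$, $(z,1)$ the three absolute values in \eqref{e:kernel} are $|1-xy|$, $|z-x|$ and $|1-yz|$.

If $|t_i-t|\le1$ and $|z-1|\le\eps/t$, the kernel of $T_{\s_i}$ is $e^{itu(x,y)}(1+O(\eps))$ on the support of $w_t$. So $|T_{\s_i}w_t(z)|\gg1$ for these $z$, and $\|T_{\s_i}w_t\|^2\gg1/t$. Now (1) follows from \eqref{e:bessel}.

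If $1\le t_\s\le M$ and $1\le z\le2$, then on the support of $w^M$ the kernel of $T_\s$ is $1+O(\eps)$ times its value at $x=y=0$. So $\|T_\s w^M\|^2\gg M^{2\kappa-2}\ge t_\s^{2\kappa}M^{-2}$, which gives (2).
\end{proof}

\section{Proof of Proposition \ref{s:mixed}}

\subsection{Action of Hecke operators}\label{s:twist}
The following lemma uses the regrouping argument of \cite{Ve} and \cite{MV}.

\begin{lem}
There is a constant $A_0$ such that, uniformly in $\fn$ and $M$,
\[
\langle\cH_\fn\Phi_M,\Phi_M\rangle=A_0|\omega(\fn)|^2+O(M^{-2\theta}).
\]
\end{lem}

\begin{proof}
Let $f_1$, $f_2$ be the images under $\nu$ of the vectors $\chi(x)$, $\chi(y)\in V_\tau$. By \eqref{e:dil},
\[
\Phi_M=R(g_M^{-1})f_1\cdot\overline{R(g_M)f_2}.
\]
Put $\gamma=\gamma_\fn$, $U'=U\cap\gamma U\gamma^{-1}$ and $\Psi_j=R(\gamma)f_j\cdot\bar f_j$. The $\Psi_j$ are functions on $X_{U'}$, and $\|\Psi_j\|_*\ll1$ uniformly in $\fn$, because the $f_j$ and their derivatives are bounded. Regrouping the four factors and applying \eqref{e:mix}, we find
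\[
\langle\cH_\fn\Phi_M,\Phi_M\rangle=\langle R(\gamma)\Phi_M,\Phi_M\rangle=\langle R(g_M^{-2})\Psi_1,\Psi_2\rangle=\langle\pr_0\Psi_1,\pr_0\Psi_2\rangle+O(M^{-2\theta}).
\]
The groups $U'$ and $U$ have the same image under the reduced norm. By strong approximation, every locally constant function $\Xi$ on $X_{U'}$ therefore descends to $X$. Hence
\[
\langle\Psi_j,\Xi\rangle=\langle R(\gamma)f_j,f_j\Xi\rangle=\langle\cH_\fn f_j,f_j\Xi\rangle=\omega(\fn)\langle|f_j|^2,\Xi\rangle .
\]
This proves the lemma with $A_0=\langle\pr_0|f_1|^2,\pr_0|f_2|^2\rangle$.
\end{proof}

\subsection{Local distributions}
The functions $\Phi_M$ and $\Phi'_M$ lie in the subspace of $L^2(X)$ fixed by all the groups $F_\fp^\times$. On this subspace the $\cT_\fp$ are commuting self-adjoint operators, and $\cH_\fn=\prod_\fp p_{n_\fp}(\cT_\fp)$. The polynomials $p_n$ depend on $q$ and are defined by
\[
p_0=1,\qquad zp_0=(q^{1/2}+q^{-1/2})p_1,\qquad zp_n=q^{1/2}p_{n+1}+q^{-1/2}p_{n-1}\quad(n\ge1).
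\]
For a polynomial $N$ in variables $z_\fp$, let $\|N\|$ be the sum of the absolute values of its coefficients in the basis $\prod_\fp p_{n_\fp}(z_\fp)$. This is the $L^1$-norm on the Hecke algebra, so it is submultiplicative.

The sequence $|\omega(\fp^n)|^2=p_n(b_\fp^{1/2})^2$ is the matrix coefficient of the tensor product of the spherical unit vectors in the unitary representation $\pi_\fp\otimes\bar\pi_\fp$ of $PGL_2(F_\fp)$. Let $Z_\fp$ be independent random variables, where $Z_\fp$ is distributed according to the spectral measure of $\cT_\fp$ at this vector. Then $\E\,p_n(Z_\fp)=|\omega(\fp^n)|^2$, and Lemma~\ref{s:twist} gives, for every polynomial $N$,
\begin{equation}\label{e:model}
\langle N(\cT)\Phi_M,\Phi_M\rangle=A_0\,\E N(Z)+O(\|N\|M^{-2\theta}).
\end{equation}

We claim that
\begin{equation}\label{e:moments}
|Z_\fp|\le2,\qquad\E Z_\fp=\frac{b_\fp\sqrt q}{q+1},\qquad\E Z_\fp^2=1+O\Big(\frac{1+b_\fp^2}{q}\Big).
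\end{equation}
The last two formulas follow from $p_1(z)=z\sqrt q/(q+1)$ and $p_2(z)=z^2/(q+1)-1/q$. For the first, the bound for the Satake parameters gives
\[
|\omega(\fp^n)|^2\ll(n+1)^2q^{-7n/9}\ll q^{-n/2}\le p_n(2).
\]
Since $z^{2k}$ is a combination of the $p_n$ with non-negative coefficients, $\E Z_\fp^{2k}\ll2^{2k}$ uniformly in $k$. Thus $|Z_\fp|\le2$ almost surely.

\subsection{The mollifier}
We may assume that $M$ is large. Following \cite{RS}, we use truncated exponentials on blocks of primes. Let $E_j(z)=\sum_{k=0}^{2j}z^k/k!$. The derivative of the even function $E_j(z)E_j(-z)$ equals $(E_j(z)-E_j(-z))z^{2j}/(2j)!$, which is non-negative for $z\ge0$. This proves the first two of the following inequalities for real $z$, and the third is clear from the power series:
\begin{equation}\label{e:E}
E_j(z)E_j(-z)\ge1,\qquad E_j(z)>0,\qquad|E_j(z)-e^z|\le4^{-j}e^{2|z|}.
\end{equation}

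Put $M_j=M^{e^{-j}}$ and $\ell_\fp=(b_\fp-b'_\fp)/(2\sqrt q)$, and define
\[
\cP_j(z)=\sum_{M_{j+1}<q\le M_j}\ell_\fp\Big(z_\fp-\frac{b_\fp+b'_\fp}{2\sqrt q}\Big),\qquad v_j=\sum_{M_{j+1}<q\le M_j}\ell_\fp^2 .
\]
Since $|\ell_\fp|\le2q^{-5/18}$, there is a constant $M_*\geq2$ such that $1+\|\cP_j\|\le M_j^2$ whenever $M_j\ge M_*$. Fix $j_0$ with $\sum_{j\ge j_0}4je^{-j}\le\theta$. From now on $j$ runs over the integers $j\ge j_0$ with $M_j\ge M_*$. By Lemma~\ref{s:primes},
\begin{equation}\label{e:vj}
v_j\ll1,\qquad\sum_jv_j=\frac m4\log\log M+O(1).
\end{equation}

Set $N_\pm=\prod_jE_j(\pm\cP_j)$. Then $\|N_\pm\|\le\prod_jM_j^{4j}\le M^\theta$. By \eqref{e:E}, the polynomials $N_\pm$ are positive and $N_+N_-\ge1$ at all real points. The operators $N_\pm(\cT)$ act by scalars on each $\s$. So Lemma~\ref{s:test}(2) and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:CS}
\sum_{1\le t_\s\le M}(D_\s D'_\s)^{1/2}\ll M^2\,\langle N_-(\cT)\Phi_M,\Phi_M\rangle^{1/2}\,\langle N_+(\cT)\Phi'_M,\Phi'_M\rangle^{1/2}.
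\end{equation}

For $|s|\le2$, Taylor's formula and \eqref{e:moments} yield
\[
\log\E e^{s\ell_\fp Z_\fp}=\frac{s\ell_\fp b_\fp}{\sqrt q}+\frac{s^2\ell_\fp^2}2+O\big(q^{-3/2}+\ell_\fp^2q^{-1/4}\big).
\]
The errors are summable over $\fp$ by Lemma~\ref{s:primes}. Therefore
\[
\log\E e^{s\cP_j(Z)}=(s+s^2/2)v_j+O(\eps_j),\qquad\eps_j\ge0,\quad\sum_j\eps_j\ll1 .
\]
The cases $s=\pm2$ show that $\E e^{2|\cP_j(Z)|}\ll1$. The case $s=-1$, together with \eqref{e:E} and $v_j\ll1$, then gives
\[
\E E_j(-\cP_j(Z))\le\exp\big(-v_j/2+O(\eps_j+4^{-j})\big).
\]
The blocks are independent, so $\E N_-(Z)\ll(\log M)^{-m/8}$ by \eqref{e:vj}. By \eqref{e:model},
\[
\langle N_-(\cT)\Phi_M,\Phi_M\rangle\ll(\log M)^{-m/8}.
\]
Interchanging $\phi$ and $\phi'$ changes the sign of $\cP_j$. Hence the other inner product in \eqref{e:CS} satisfies the same bound, and Proposition~\ref{s:mixed} follows. \qed

\section{The quadrilinear functional}

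\subsection{Reduction to two variables}\label{s:red}
Define an invariant functional $\cI$ on $V_\tau\otimes V_{\tau'}\otimes V_{\bar\tau}\otimes V_{\bar\tau'}$ by
\[
\cI(v_1\otimes v_2\otimes v_3\otimes v_4)=\int_X\nu(v_1)\nu'(v_2)\bar\nu(v_3)\bar\nu'(v_4)=\big\langle\mu(v_1\otimes v_3),\mu'(\bar v_4\otimes\bar v_2)\big\rangle .
\]
Then $H_\Delta(w)=\cI(w\otimes\bar w)$. Inserting $\pr_0$ and $\pr_\s$ in the inner product, we obtain a decomposition into invariant functionals
\[
\cI=\cI_{triv}+\sum_\s\cI_\s .
\]
We regard these as distributions in the variables $\xi=(x,y)$ and $\xi'=(x',y')$, where $x,y,x',y'$ are the coordinates in the four factors, in this order.

Let $P\subset G$ be the identity component of the stabilizer of the line through $(1,1)$. If this line is taken as the point at infinity, $P$ becomes the group of increasing affine maps. In the affine coordinate $1/(1-x)$, the distance between the two points of the pair $\xi$ is $e^{u(\xi)}$. So for $\xi'$ near $0$ there is a unique $p_{\xi'}\in P$ with $p_{\xi'}0=\xi'$, and
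\begin{equation}\label{e:cocycle}
u(p_{\xi'}\xi)=u(\xi)+u(\xi').
\end{equation}

Let $\Omega=(-\frac1{10},\frac1{10})^2$, and let $\Omega'$ be a small disc around $0$. The points $(p_{\xi'}\xi,\xi')$ with $\xi\in\Omega$, $\xi'\in\Omega'$ form a neighborhood $\mathcal O$ of the origin in $\R^4$. In these coordinates $P$ moves only $\xi'$, and does so locally transitively. Consequently each invariant functional $\mathcal J$ depends smoothly on $\xi'$, and is determined on $\mathcal O$ by its restriction $\mathcal J^0$ to $\xi'=0$, which is a distribution on $\Omega$:
\begin{equation}\label{e:flat}
\mathcal J(W)=\mathcal J^0(W^\flat),\qquad W^\flat(\xi)=\int j(\xi,\xi')W(p_{\xi'}\xi,\xi')\,d\xi'\qquad(W\in C_c^\infty(\mathcal O)).
\end{equation}
Here $j$ is a smooth non-vanishing function which does not depend on $\mathcal J$. Conversely, if $W\in C_c^\infty(\Omega)$ and $\vartheta\in C_c^\infty(\Omega')$ has integral $1$, then
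\begin{equation}\label{e:sharp}
\mathcal J^0(W)=\mathcal J(W^\sharp),\qquad W^\sharp(p_{\xi'}\xi,\xi')=W(\xi)\vartheta(\xi')/j(\xi,\xi').
\end{equation}

We record three consequences. First, by \eqref{e:cocycle} and \eqref{e:flat} there is $\Theta\in C_c^\infty(\Omega)$, independent of $t$, such that
\begin{equation}\label{e:Theta}
H_\Delta(w_t)=\cI^0(\Theta e^{-itu}).
\end{equation}
Second, by \eqref{e:HS} and \eqref{e:sharp} there are an integer $k_0$ and numbers $n_\s\geq0$ such that
\begin{equation}\label{e:order}
|\cI^0(W)|\ll\|W\|_{C^{k_0}},\qquad|\cI_\s^0(W)|\le n_\s\|W\|_{C^{k_0}},\qquad\sum_\s n_\s<\infty .
\end{equation}
Third, the elements $g_c$ fix $\xi'=0$. By \eqref{e:dil}, invariance under them gives
\begin{equation}\label{e:torus}
\cI^0\big((\cD+\kappa-\kappa')W\big)=0,\qquad\cD=x\partial_x-y\partial_y .
\end{equation}

\subsection{The differential equation}\label{s:ode}
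The next lemma is the Casimir equation for conformal blocks (cf.\ \cite{DO}) in normal form. It applies to all $\s$, including the discrete series.

\begin{lem}
On the set $xy>0$ write $\zeta=xy=\cosh^{-2}(r/2)$ with $r>0$. On this set
\[
\cI^0_\s=|x|^{\kappa-1}|y|^{\kappa'-1}\zeta^{\frac12}(1-\zeta)^{-\frac14-\frac{\alpha+\beta}2}\,\psi_\s(r),
\]
where $\psi_\s$ is a solution of
\begin{equation}\label{e:ode}
\psi''+t_\s^2\psi=\cV\psi .
\end{equation}
The function $\cV$ does not depend on $\s$. It and all its derivatives are $O(e^{-r})$ for $r\ge1$.
\end{lem}

\begin{proof}
The $G$-orbits on quadruples of distinct points are the fibers of the cross-ratio
\[
\zeta=\frac{(x-x')(y-y')}{(1-xy')(1-x'y)} .
\]
Comparing degrees of homogeneity, we see that on the part of $\mathcal O$ where $\zeta>0$,
\[
\cI_\s=|x-x'|^{\kappa-1}|y-y'|^{\kappa'-1}(1-xy')^{-\alpha}(1-x'y)^{-\beta}(1-x'y')^{\alpha+\beta}f(\zeta)
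\]
for a distribution $f$ in one variable.

In the variable $x$ the Lie algebra acts on functionals through $L_-=\partial_x$, $L_0=x\partial_x+\frac{1+\tau}2$ and $L_+=x^2\partial_x+(1+\tau)x$. In $x'$ it acts in the same way with $\bar\tau$ in place of $\tau$. The Casimir operator $L_0^2-L_0-L_+L_-$ of the diagonal action on $(x,x')$ multiplies $\cI_\s$ by $-\frac14-t_\s^2$. After the factor $|x-x'|^{\kappa-1}$ is taken out, this operator becomes
\[
-(x-x')^2\partial_x\partial_{x'}-\alpha(x-x')(\partial_x+\partial_{x'}).
\]
Applying it and setting $x'=y'=0$, we get
\[
\zeta^2(1-\zeta)f''-(1+\alpha+\beta)\zeta^2f'-\alpha\beta\zeta f=-(\tfrac14+t_\s^2)f .
\]
Since $d\zeta/dr=-\zeta\sqrt{1-\zeta}$, the operator on the left is $\partial_r^2+p\,\partial_r-\alpha\beta\zeta$, where
\[
p=\big(1+(\alpha+\beta-\tfrac12)\zeta\big)(1-\zeta)^{-1/2}.
\]
The logarithmic derivative of $\zeta^{\frac12}(1-\zeta)^{-\frac14-\frac{\alpha+\beta}2}$ with respect to $r$ is $-p/2$. This gives \eqref{e:ode} with $\cV=\frac14(p^2-1)+\frac12\partial_rp+\alpha\beta\zeta$, which is analytic in $|\zeta|<1$ and vanishes at $\zeta=0$.
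\end{proof}

\subsection{Principal series}\label{s:princ}
Fix $r_1$ with $\cosh(r_1/2)>10$.

\begin{lem}
If $t=t_\s$ is real and sufficiently large, then for $r\ge r_1$
\[
\psi_\s(r)=c_+e^{itr}+c_-e^{-itr}+O\big(|a_\s a'_\s|\,t^{-3/2}\big),\qquad c_\pm\ll|a_\s a'_\s|\,t^{-1/2}.
\]
\end{lem}

\begin{proof}
On quadruples of distinct points, $\cI_\s$ is given by the absolutely convergent integral
\[
a_\s\overline{a'_\s}\int_\R K_{\tau,\bar\tau,2it}(x,x',z)\,\overline{K_{\tau',\bar\tau',2it}(y',y,z)}\,dz ,
\]
with the signs inserted if $\s$ is twisted. Put $x'=y'=0$ and replace $z$ by $xz$. For $xy>0$ this gives
\[
\cI_\s^0=a_\s\overline{a'_\s}\,|x|^{\kappa-1}|y|^{\kappa'-1}\zeta^{\frac12-it}J_t(\zeta),
\]
where $J_t$ is the integral of Lemma~\ref{s:osc}. By that lemma, $\psi_\s\ll|a_\s a'_\s|t^{-1/2}$ on $[r_1,r_1+1]$.

Let $\psi^0=c_+e^{itr}+c_-e^{-itr}$ have the same value and derivative at $r_1$ as $\psi_\s$. Then
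\[
\psi_\s(r)=\psi^0(r)+\frac1t\int_{r_1}^r\sin(t(r-r'))\,\cV(r')\psi_\s(r')\,dr' .
\]
As $\cV$ is integrable, Gronwall's inequality gives $\psi_\s-\psi^0\ll(|c_+|+|c_-|)/t$ on $[r_1,\infty)$. The maximum of $|\psi^0|$ on $[r_1,r_1+1]$ is $|c_+|+|c_-|$. For large $t$ it is therefore at most twice the maximum of $|\psi_\s|$ there.
\end{proof}

\section{Proof of Proposition \ref{s:short}}

\subsection{Decomposition of the test function}
Fix a Schwartz function $h\ge0$ with $h\ge1$ on $[-2,2]$, such that $\hat h(s)=\int h(t)e^{-its}dt$ is supported in $[-1,1]$. Integrate the non-negative function \eqref{e:Theta} against $h((t-T)/H)$. By Lemma~\ref{s:test}(1),
\begin{equation}\label{e:start}
\sum_{|t_i-T|\le H}d_i\ll T^{1+\kappa+\kappa'}H\,\cI^0(W),\qquad W=\Theta\,\hat h(Hu)\,e^{-iTu}.
\end{equation}

Choose $\chi_0\in C_c^\infty((-2,2)^2)$ equal to $1$ on $[-1,1]^2$. The function $\chi_0(\xi)-\chi_0(2\xi)$ vanishes on $[-\frac12,\frac12]^2$. We can therefore write it as a sum $\rho_0+\rho_++\rho_-$ of smooth functions supported in $[-2,2]^2$, where $|x-y|\ge\frac18$ on the support of $\rho_0$, and $\rho_\pm$ is supported in $\pm[\frac14,2]^2$.

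Put $\delta_0=T^{-1+\eta}$, where the constant $0<\eta\le\frac14$ is chosen in Section~\ref{s:origin}. Then
\[
W=W\chi_0(\xi/\delta_0)+\sum_\delta\big(W\rho_0(\xi/\delta)+W\rho_+(\xi/\delta)+W\rho_-(\xi/\delta)\big),
\]
where $\delta$ runs over the $O(\log T)$ numbers $2^n\delta_0\le\frac15$, $n\ge1$.

By an \emph{amplitude} we mean a smooth function such that the diameter of its support and each of its $C^k$-norms are bounded independently of $T$, $H$, $\delta$ and $\s$.

\subsection{Contribution of the origin}\label{s:origin}
We claim that
\begin{equation}\label{e:origin}
\cI^0\big(W\chi_0(\xi/\delta_0)\big)\ll T^{-\kappa-\kappa'}.
\end{equation}
We have $u=x+y+O(|\xi|^2)$, $T\delta_0^2\le1$ and $H\delta_0\le1$. So the test function in \eqref{e:origin} is $W_0=e^{-iT(x+y)}A(\xi/\delta_0)$ for an amplitude $A$.

The representations $V_\tau$, $V_{\tau'}$ are irreducible under the identity component of $G$, which acts trivially on locally constant functions. Hence $\cI_{triv}$ is a multiple of the product of the two invariant Hermitian forms. By their description in Section~\ref{s:models},
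\[
\cI^0_{triv}(W_0)\ll\iint\delta_0^2\,\big|\hat A(\delta_0(s+T),\delta_0(s'+T))\big|\,|s|^{-\kappa}|s'|^{-\kappa'}ds\,ds'\ll T^{-\kappa-\kappa'},
\]
since $\hat A$ decays rapidly, $T\delta_0\ge1$ and $\kappa,\kappa'<1$.

Next let $A_1(x,x')$ and $A_2(y,y')$ be smooth and supported in a fixed bounded set. By \eqref{e:dil}, dividing their arguments by $\delta_0$ turns them into $\delta_0^{1+\kappa}g_{\delta_0}A_1$ and $\delta_0^{1+\kappa'}g_{\delta_0}^{-1}A_2$. So \eqref{e:mix} and the continuity of $\mu$, $\mu'$ give, for $\tilde A=A_1A_2$ and some fixed $k$,
\[
(\cI-\cI_{triv})\big(\tilde A(\xi/\delta_0,\xi'/\delta_0)\big)\ll\delta_0^{2+\kappa+\kappa'+2\theta}\|\tilde A\|_{C^k}.
\]
By Fourier expansion the same holds, with a larger $k$, for every $\tilde A$ supported in a fixed bounded set.

Apply \eqref{e:sharp} with $\vartheta(\xi')=\delta_0^{-2}\vartheta_1(\xi'/\delta_0)$, where $\vartheta_1$ is fixed. Then $W_0^\sharp=\delta_0^{-2}\tilde A(\xi/\delta_0,\xi'/\delta_0)$, where $\tilde A$ has bounded support and $\|\tilde A\|_{C^k}\ll T^{k\eta}$. Thus
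\[
(\cI^0-\cI_{triv}^0)(W_0)\ll\delta_0^{\kappa+\kappa'+2\theta}T^{k\eta}.
\]
We fix $\eta$ so small that $\eta(k+2+2\theta)\le2\theta$. This proves \eqref{e:origin}.

\subsection{Terms without critical points}
We have $\cD u=(x-y)/((1-x)(1-y))$, so $|\cD u|\asymp\delta$ on the support of $\rho_0(\xi/\delta)$. For $A$ supported there, \eqref{e:torus} gives
\[
\cI^0(Ae^{-iTu})=\cI^0\Big(e^{-iTu}\,(\cD+\kappa-\kappa')\frac{A}{iT\,\cD u}\Big).
\]
Start with $A=\Theta\,\hat h(Hu)\rho_0(\xi/\delta)$. Its derivatives of order $n$ in the variable $\xi/\delta$ are $O((1+H\delta)^n)$. Each application of the identity therefore gains a factor $(1+H\delta)/(T\delta)\le2T^{-\eta}$. After $N$ steps the test function has $C^{k_0}$-norm $O_N(T^{k_0-N\eta})$. By \eqref{e:order},
\begin{equation}\label{e:nonstat}
\cI^0\big(W\rho_0(\xi/\delta)\big)\ll T^{-3}.
\end{equation}

\subsection{Terms with critical points}
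On the support of $W_\pm=W\rho_\pm(\xi/\delta)$ we have $|u|\asymp\delta$. So $W_\pm=0$ unless $\delta\ll1/H$. Put $M=T\delta$; then $T^\eta\le M\ll T/H$.

Use the coordinates $x=\pm\zeta^{1/2}e^s$, $y=\pm\zeta^{1/2}e^{-s}$, with $\zeta=\cosh^{-2}(r/2)$. On the support of $W_\pm$, both $s$ and $r+2\log\delta$ are bounded. By Lemma~\ref{s:ode},
\[
\cI_\s^0(W_\pm)=\delta^{1+\kappa+\kappa'}\iint\psi_\s(r)A_1(r,s)e^{-iMu/\delta}\,ds\,dr
\]
with an amplitude $A_1$. The function
\[
u/\delta=\delta^{-1}\big(\log(1-\zeta)-\log(1\mp2\zeta^{1/2}\cosh s+\zeta)\big)
\]
has bounded derivatives. As a function of $s$ it has the single critical point $s=0$, where the second derivative has absolute value $\asymp1$ and $u=\pm2\log\coth(r/4)$. The stationary phase method, with $r$ as a parameter, gives
\begin{equation}\label{e:onevar}
\cI_\s^0(W_\pm)=\delta^{1+\kappa+\kappa'}M^{-1/2}\int\psi_\s(r)A(r)e^{iM\varphi(r)}dr .
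\end{equation}
Here $A$ is an amplitude and $\varphi'(r)=\pm1/(\delta\sinh(r/2))$. On an interval containing the support of $A$, all derivatives of $\varphi$ are bounded, $|\varphi''|\gg1$, and $2/C_0\le|\varphi'|\le C_0/2$ for a constant $C_0$. We distinguish two cases.

\medskip
\emph{Case 1: $t_\s^2\notin[M^2/C_0^2,\,C_0^2M^2]$.} This includes the discrete and the complementary series. The function $Q=t_\s^2-M^2\varphi'^2$ satisfies $|Q|\gg M^2$, and its derivatives are $O(M^2)$. So $M^2A/Q$ is an amplitude, and
\[
(\partial_r^2+t_\s^2-\cV)\big(Q^{-1}Ae^{iM\varphi}\big)=(A-M^{-1}A^{(1)})e^{iM\varphi}
\]
for an amplitude $A^{(1)}$. By \eqref{e:ode}, the integral of the left side against $\psi_\s$ vanishes. Repeating this $N$ times, we replace $A$ in \eqref{e:onevar} by $M^{-N}A^{(N)}$ for an amplitude $A^{(N)}$.

Multiplying by a fixed bump function of $s$ and using Lemma~\ref{s:ode} again, we can write $\int\psi_\s A^{(N)}e^{iM\varphi}dr$ as the value of $\cI_\s^0$ on a function of $C^{k_0}$-norm $O_N(T^{k_0+3})$. Since $M\ge T^\eta$ and $N$ is arbitrary, \eqref{e:order} shows that all these $\s$ together contribute $O(T^{-3})$.

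\medskip
\emph{Case 2: $M/C_0\le t_\s\le C_0M$.} Insert the formula of Lemma~\ref{s:princ} in \eqref{e:onevar}. The phases $M\varphi(r)\pm t_\s r$ have second derivatives $\gg M$ in absolute value. Van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St} for the main terms and the trivial bound for the remainder give
\[
\int\psi_\s Ae^{iM\varphi}dr\ll|a_\s a'_\s|\,M^{-1}.
\]
Since $|a_\s a'_\s|\asymp M^{-\kappa-\kappa'}(D_\s D'_\s)^{1/2}$ and $\delta=M/T$, we obtain
\begin{equation}\label{e:res}
\cI_\s^0(W_\pm)\ll T^{-1-\kappa-\kappa'}\,t_\s^{-1/2}(D_\s D'_\s)^{1/2}.
\end{equation}

It remains to consider $\cI^0_{triv}(W_\pm)$. The proof of Lemma~\ref{s:ode} applies to $\cI_{triv}$, with $-\frac14$ in place of $t_\s^2$. So this term is $O(T^{-3})$ by the argument of Case~1.

\subsection{End of the proof}
A given $\s$ falls under Case~2 for $O(1)$ values of $\delta$, and only if $1\le t_\s\le CT/H$ for a suitable constant $C$. Adding \eqref{e:origin}, \eqref{e:nonstat} and \eqref{e:res}, we find
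\[
\cI^0(W)\ll T^{-\kappa-\kappa'}\Big(1+\frac1T\sum_{1\le t_\s\le CT/H}t_\s^{-1/2}(D_\s D'_\s)^{1/2}\Big).
\]
Together with \eqref{e:start} this proves Proposition~\ref{s:short}. \qed

\appendix

\section{A sum over primes}

\subsection{}\label{s:primes}
Recall that $m$ is defined by \eqref{e:m}.

\begin{lem}
For $x\ge2$ we have $\sum_{q\le x}(b_\fp-b'_\fp)^2/q=m\log\log x+O(1)$.
\end{lem}

\begin{proof}
For unitary cuspidal $\Pi$ and $\Pi'$, the Euler product $L^S(s,\Pi\times\tilde\Pi')$ converges absolutely for $\mathrm{Re}\,s>1$. At $s=1$ it has a simple pole if $\Pi\simeq\Pi'$, and a finite non-zero limit otherwise (\cite{JS}, \cite{Sh}). The adjoint lifts are self-dual. Hence
\[
\frac{L^S(s,\Ad\pi\times\Ad\pi)\,L^S(s,\Ad\pi'\times\Ad\pi')}{L^S(s,\Ad\pi\times\Ad\pi')^2}
\]
has a pole of order exactly $m$ at $s=1$.

The traces of the Satake parameters of $\Ad\pi$ and $\Ad\pi'$ are $b_\fp-1$ and $b'_\fp-1$. The Satake parameters of the three products are at most $q^{4/9}$ in absolute value, so higher prime powers contribute $O(1)$ to the logarithm. Therefore
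\[
\Sigma(\eps):=\sum_\fp(b_\fp-b'_\fp)^2q^{-1-\eps}=m\log(1/\eps)+O(1)\qquad(0<\eps\le3).
\]
The terms are non-negative, and $\Sigma(\eps)-\Sigma(2\eps)\ll1$. Taking $\eps=1/\log x$, we see that the sum of $(b_\fp-b'_\fp)^2/q$ over $x^{1/e}<q\le x$ is bounded uniformly in $x$. Splitting the primes into blocks of this kind, we conclude that the sum in the lemma differs from $\Sigma(1/\log x)$ by $O\big(\sum_{n\ge0}(e^{-n}+\exp(-e^n))\big)=O(1)$.
\end{proof}

\section{An oscillatory integral}

\subsection{}\label{s:osc}
For $0<\zeta<1$ let $\epsilon(z)=\pm1$ be constant on each component of $\R\setminus\{0,1,1/\zeta\}$, and put
\[
J_t(\zeta)=\int_\R\epsilon(z)\,|z|^{-\frac12+\alpha-it}\,|z-1|^{-\frac12-\alpha-it}\,|1-\zeta z|^{-\frac12-\beta+it}\,dz .
\]

\begin{lem}
We have $J_t(\zeta)\ll t^{-1/2}$ for $t\ge1$, uniformly for $\zeta$ in a compact subset of $(0,1)$.
\end{lem}

\begin{proof}
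The oscillating factor is $|f(z)|^{it}$, where $f(z)=(1-\zeta z)/(z(z-1))$. The function $f$ has simple zeros at $1/\zeta$ and $\infty$, and simple poles at $0$ and $1$. We use a smooth partition of unity on the projective line.

Near each of these four points $w=f^{\pm1}$ is a local coordinate. The contribution of either side of the point has the form $\int_0^\infty w^{-\frac12+i\gamma\pm it}A(w)\,dw$, with $\gamma$ real and fixed and $A\in C_c^\infty(\R)$. One integration by parts shows that it is $O(1/t)$.

Away from the four points the integrand is smooth. The critical points of $\log|f|$ are the roots of $\zeta z^2-2z+1$, which are simple. Van der Corput's lemma gives $O(t^{-1/2})$ for this part.
\end{proof}

\end{document}
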